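\documentclass[oneside,letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Hi}{\mathcal H}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title[Morse theory with singular curves]{Morse Theory for Normal Geodesics\\ on Arbitrary Sub-Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\D,g)$ be a complete sub-Riemannian manifold and let $x\in M$. The space of horizontal curves from $x$ to $y$ may contain singular curves for every $y$, so that classical Morse theory does not apply to its action functional. We show that the main conclusions of the theory hold nonetheless, for a residual set of endpoints $y$ and with no hypothesis on the singular curves. The normal geodesics from $x$ to $y$ are nondegenerate, and they satisfy the {\em Morse inequalities\/} for the loop space of $M$ unless infinitely many of them have the same index. If $M$ is not contractible there are infinitely many such geodesics, of unbounded length; this is the sub-Riemannian form of {\em Serre's theorem}. If $M$ is closed and simply connected, their number obeys Gromov's lower bound. For distributions of step two we also obtain Serre's theorem for every pair of points, and a closed geodesic on every closed manifold.
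\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The purpose of this paper is to extend to all complete sub-Riemannian manifolds the classical relations between the geodesics joining two points and the topology of the loop space (see \cite{Milnor,Serre,Gromov}).

The setting is the following. We are given a connected $n$-dimensional manifold $M$, a smooth bracket generating distribution $\D\subset TM$ and a smooth metric $g$ on $\D$ whose distance is complete. The {\em normal geodesics\/} are the projections of the solutions of the degenerate Hamiltonian
\[H(p)=\tfrac12\,g^{-1}(p\vert_\D,p\vert_\D),\qquad p\in TM^*.\]
We fix $x\in M$ and denote by $\Omega_y$ the space of horizontal curves from $x$ to $y$. It is a fiber of the {\em endpoint map\/} $E$, whose critical points are the {\em singular curves}. On the regular part of $\Omega_y$, the critical points of the action $\frac12\int g(\dot\gamma,\dot\gamma)\,\dd t$ are exactly the normal geodesics. Piccione and Tausk \cite{PT} proved this for general hyper-regular constrained Lagrangians, and proposed their result as the framework for an index theory.

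A global theory meets an obstacle. The space $\Omega_y$ has the homotopy type of the based loop space $\Omega M$ (see \cite{Ge,Sarychev,BL}), but a minimax procedure on it may end at a singular curve that does not solve the Hamilton equations. This happens already for minimizers \cite{Mo}. Accordingly, the multiplicity results known to us all restrict the singular curves in some way. Those of \cite{GGP,GGPT} concern distributions of corank one and a transverse target curve, for which there are no singular curves. Boarotto and Lerario \cite{BL} proved Serre's theorem when $y$ is a regular value of $E$, and for contact distributions. Agrachev, Boarotto and Lerario \cite{ABL} showed how to deform the sublevels of the action past singular curves of a special type, called soft; this covers generic distributions of rank at least three. The general case would have followed, for almost every $y$, from the Sard conjecture for $E$. However, Lerario, Rizzi and Tiberio \cite{LRT} have recently constructed an endpoint map with {\em no regular values}, and Wang and Zelenko \cite{WZ} have given an equiregular example.

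Our main result (Theorem~\ref{thm:main}) is that Morse theory does not need the Sard property. It holds for every $(M,\D,g)$ and for all $y$ in a residual subset of $M$. Each minimax value of the action, in degree $k$, is a limit of actions of normal geodesics from $x$ to $y$ with index between $k-n$ and $k$. Moreover, if the number $N_j$ of normal geodesics of index $j$ is finite for $j\le k$, then $\Omega M$ has a cell decomposition with exactly $N_j$ cells in each dimension $j\le k$. It follows that on a non contractible manifold a generic point is joined to $x$ by infinitely many normal geodesics (Corollary~\ref{cor:serre}), and that Gromov's estimate for their number remains true (Corollary~\ref{cor:gromov}). As far as we know, the only comparable statement available in this generality was the existence of {\em one\/} normal geodesic, a minimizer, for an open and dense set of endpoints, due to Rifford and Tr\'elat \cite{RT} and to Agrachev \cite{Ag}.

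The method also applies to a prescribed endpoint, provided that it is not reached by a Goh curve (Theorem~\ref{thm:allpairs}). In particular it applies to every pair of points when $\D$ has step two. For these distributions we prove the Lyusternik--Fet theorem as well (Theorem~\ref{thm:closed}); on simply connected manifolds this was known for contact distributions \cite{LM}.

The proof of Theorem~\ref{thm:main} never uses a differentiable structure on $\Omega_y$. We let the endpoint move in a small ball and add to the action a convex function of the endpoint. The new functional is smooth on an open subset of a Hilbert space, and all its critical points are normal geodesics. Their endpoints are close to $y$, but different from $y$ in general. The key observation is that nondegenerate geodesics persist when the endpoint moves, and that the bracket generating condition makes them {\em dense\/} among all normal geodesics (Proposition~\ref{prop:dense}). A Baire category argument then brings the endpoints back to $y$. For minimizers, adding a function of the endpoint is the device of \cite{RT,Ag}. The main technical point is to show that the added term carries almost none of the minimax value (Lemma~\ref{lem:postponed}); here we borrow Struwe's monotonicity argument \cite{Struwe}.

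The material is arranged as follows. Section~\ref{sec:horizontal} recalls the properties of the endpoint map and compares its nearby fibers. In Subsection~\ref{sub:regular} we study the nondegenerate solutions of the Hamilton equations, and in Subsection~\ref{sub:penal} the penalized functionals. The main theorem and its consequences are stated in Section~\ref{sec:main}, and the proof is given in Subsections~\ref{sub:count} and~\ref{sub:proof}. Section~\ref{sec:goh} deals with prescribed endpoints and with closed geodesics.

\section{The Space of Horizontal Curves and its Topology}\label{sec:horizontal}

In this section we fix the notation and collect some facts on horizontal curves. Most of them are standard; we refer to \cite[Chapters~3 and~8]{ABB}.

\subsection{The endpoint map}
Throughout the paper $(M,\D,g)$ is complete, as in the Introduction, and $x\in M$ is fixed. By embedding $\D$ isometrically in a trivial bundle we find smooth vector fields $X_1,\ldots,X_m$ that span $\D$ and satisfy
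\[g(v,v)=\min\Big\{|u|^2:\ u\in\R^m,\ \sum_iu_iX_i=v\Big\},\qquad v\in\D.\]
We describe horizontal curves by their {\em controls\/} $u\in\Hi=L^2([0,1],\R^m)$, and the {\em action\/} is $J(u)=\frac12\|u\|^2$. By completeness, the flow $P_u^t$ of $\sum_iu_i(t)X_i$ is defined on $M$ for all $t\in[0,1]$. We set
\[E_q(u)=P^1_u(q),\qquad E=E_x.\]
The map $(q,u)\mapsto E_q(u)$ is smooth. Let $Y_i^t=(P^t_u)^{-1}_*X_i$. If $h$ is a smooth function near $E_q(u)$ and $\tilde h=h\circ P_u^1$, then
\begin{multline}\label{eq:expansion}
h\big(E_q(u+v)\big)=\tilde h(q)+\int_0^1\sum_iv_i(t)\,(Y_i^t\tilde h)(q)\,\dd t\\
+\iint_{s<t}\sum_{i,j}v_i(s)\,v_j(t)\,(Y_i^sY_j^t\tilde h)(q)\,\dd s\,\dd t+O(\|v\|^3).
\end{multline}
The kernels in this formula are continuous. Moreover, if $u_\nu\to u$ weakly, then $P^t_{u_\nu}\to P^t_u$ with all derivatives on compact sets, uniformly in $t$. This gives the following:

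\begin{lem}\label{lem:weak}
If $q_\nu\to q$ and $u_\nu\to u$ weakly, then $E_{q_\nu}(u_\nu)\to E_q(u)$. In a chart around this point, the first and second differentials of $E_{q_\nu}$ at $u_\nu$ converge in norm to those of $E_q$ at $u$. The components of the second differential are represented by compact operators.\qed
\end{lem}

\subsection{The fibers of the endpoint map}
For $y\in M$ and $c\in\left]0,\infty\right]$ we write
\[\Omega_y=E^{-1}(y),\qquad\Omega_y^c=\{u\in\Omega_y:J(u)<c\}.\]
The natural map from $\Omega_y$ to the space of continuous paths from $x$ to $y$ is a weak homotopy equivalence, whether or not $y$ is a regular value of $E$ (see \cite{BL}, and \cite{Ge,Sarychev} for earlier versions). Unless otherwise stated, homology is singular homology with coefficients in an arbitrary field.

\begin{defin}
We denote by $b_k$ the dimension of $H_k(\Omega_y)\cong H_k(\Omega M)$, and by $\beta_k(y,c)$ the rank of the map $H_k(\Omega_y^c)\to H_k(\Omega_y)$. The {\em minimax value\/} $c(\alpha)$ of a non zero class $\alpha\in H_k(\Omega_y)$ is the infimum of the numbers $c$ for which $\alpha$ lies in the image of this map.
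\end{defin}

Since cycles are compact, $\beta_k(y,c)=\sup_{c'<c}\beta_k(y,c')$. To compare nearby fibers we need a continuous way of joining nearby points.

\begin{lem}\label{lem:section}
Let $C\subset M$ be compact and $\eps>0$. There exist $v\in\Hi$, a neighborhood $\mathcal O$ of $\{(q,q):q\in C\}$ in $M\times M$, and a continuous map $\sigma:\mathcal O\to\Hi$ such that
\[E_q\big(\sigma(q,q')\big)=q',\qquad\sigma(q,q)=v,\qquad E_q(sv)=q\quad\text{for all }s\in[0,1].\]
The trajectory of $\sigma(q,q')$ from $q$ stays at distance less than $\eps$ from $q$. If $C$ is a point, we may also require $\|\sigma\|<\eps$.
\end{lem}
\begin{proof}
The proof of the Chow--Rashevskii theorem shows that each $E_q$ is a submersion at some control $w$ with $\|w\|<\eps/2$. The same $w$ works for all nearby points, so finitely many controls $w_1,\ldots,w_l$ suffice for a neighborhood of $C$. Let $v$ be the concatenation, on equal time intervals, of $w_1,\bar w_1,\ldots,w_l,\bar w_l$, where $\bar w(t)=-w(1-t)$. Then $E_q(sv)=q$, and $E_q$ is a submersion at $v$ for $q$ near $C$. Hence the map
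\[T_qM^*\ni\xi\longmapsto\Big(q,\,E_q\big(v+\dd E_q(v)^*\xi\big)\Big)\]
is a diffeomorphism from a neighborhood of the zero section over $C$ onto an open set $\mathcal O$. Put $\sigma=v+\dd E_q(v)^*\xi$. The trajectory of $v$ stays within $\eps/2$ of $q$, and $\|v\|<\eps$ if $l=1$. It now suffices to shrink $\mathcal O$.
\end{proof}

\begin{lem}\label{lem:retract}
Let $y\in M$ and $0<\eps<\frac12$. If $B$ is a sufficiently small coordinate ball centered at $y$, the inclusion $\Omega_y\subset E^{-1}(B)$ is a homotopy equivalence, and it has a homotopy inverse $R$ with
\begin{equation}\label{eq:retract}
J\big(R(u)\big)\le(1+2\eps)\,J(u)+\eps.
\end{equation}
\end{lem}
\begin{proof}
Let $u*_\tau w$ be the control that runs through $u$ in time $1-\tau$ and then through $w$ in time $\tau$. Its action is $J(u)/(1-\tau)+J(w)/\tau$. Apply Lemma~\ref{lem:section} with $C=\{y\}$, assume that $B\times B\subset\mathcal O$, and set
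\[R(u)=u*_\eps\sigma\big(E(u),y\big).\]
Then \eqref{eq:retract} holds. Moving the second argument of $\sigma$ along the segment from $y$ to $E(u)$ deforms $R(u)$ into $u*_\eps v$. We continue with $u*_\eps(sv)$ as $s$ goes from $1$ to $0$, and then with $u*_\tau0$ as $\tau$ goes from $\eps$ to $0$. This homotopy from $R$ to the identity preserves both $E^{-1}(B)$ and $\Omega_y$.
\end{proof}

\section{The Hamilton Equations and the Penalized Action Functionals}\label{sec:hamilton}

In this section we relate the solutions of the Hamilton equations to the critical points of functionals with a free endpoint. Singular curves are allowed throughout.

\subsection{Regular covectors}\label{sub:regular}
Put $h_i(p)=p(X_i)$, so that $H=\frac12\sum_ih_i^2$. For $p\in T_xM^*$ let $\Gamma_p:[0,1]\to TM^*$ be the solution of the Hamilton equations with $\Gamma_p(0)=p$, which exists by completeness. We write
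\[u_p=(h_i\circ\Gamma_p)_{i=1}^m,\qquad\lambda_p=\Gamma_p(1),\qquad\exp(p)=E(u_p).\]
The corresponding normal geodesic has action $J(u_p)=H(p)$ and length $\sqrt{2H(p)}$. In a chart around $\exp(p)$ we define a self-adjoint operator $A_p$ on $\Hi$ by
\[\langle A_pv,v\rangle=\|v\|^2-\lambda_p\big(\dd^2E(u_p)(v,v)\big).\]
It is a compact perturbation of the identity, and it depends continuously on $p$ in norm. When no confusion is possible we abbreviate $\dd E(u_p)$ to $\dd E$.

\begin{lem}\label{lem:lagrange}
The map $p\mapsto(u_p,\lambda_p)$ is a bijection onto the set of pairs $(u,\lambda)$, with $\lambda\in T_{E(u)}M^*$, such that $u=\dd E(u)^*\lambda$. In a chart, its differential at $p$ is an isomorphism onto the space of pairs $(v,\mu)\in\Hi\times{\R^n}^*$ such that
\begin{equation}\label{eq:jacobi}
A_pv=\dd E^*\mu.
\end{equation}
\end{lem}
\begin{proof}
Given any pair $(u,\lambda)$, let $\Gamma$ solve $\dot\Gamma=\sum_iu_i\vec h_i(\Gamma)$ with $\Gamma(1)=\lambda$. Thus $\Gamma$ is obtained by transporting $\lambda$ with the flow of $u$, and $\Gamma(0)\in T_xM^*$. By \eqref{eq:expansion},
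\[u-\dd E(u)^*\lambda=(u_i-h_i\circ\Gamma)_{i=1}^m.\]
The first assertion follows, since $\vec H=\sum_ih_i\vec h_i$.

Differentiating this identity in the direction $(v,\mu)$ gives
\[A_pv-\dd E^*\mu=\big(v_i-\dd h_i(\delta\Gamma)\big)_{i=1}^m,\]
where $\delta\Gamma$ is the variation of $\Gamma$ and $\delta\Gamma(0)$ is vertical. If this vanishes, $\delta\Gamma$ solves the linearized Hamilton equations. Then $(v,\mu)$ is the derivative of $(u_p,\lambda_p)$ in the direction $\delta\Gamma(0)$, which is determined by $(v,\mu)$. Conversely, every such derivative satisfies \eqref{eq:jacobi}.
\end{proof}

Differentiating $H(p)=J(u_p)$ and using $u_p=\dd E^*\lambda_p$, we obtain on $T_xM^*$ the identity
\begin{equation}\label{eq:gauss}
\dd H(p)=\lambda_p\circ\dd\exp(p).
\end{equation}

\begin{defin}
The {\em index\/} $\ind(p)$ of $p$, or of $\Gamma_p$, is the index of the quadratic form $\langle A_pv,v\rangle$ on $\Ker(\dd E)$. It is finite and independent of the chart. We call $p$ {\em regular\/} if $\dd\exp(p)$ is invertible. A {\em sheet\/} is a smooth local inverse $q\mapsto p(q)$ of $\exp$ on a connected open set, and its {\em action function\/} is $f(q)=H\big(p(q)\big)$.
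\end{defin}

\begin{lem}\label{lem:sheet}
Let $p$ be regular. Then $\dd E$ is onto and $A_p$ is nondegenerate on $\Ker(\dd E)$; in particular, the index is constant on each sheet. If $f$ is the action function of a sheet through $p$, then $\dd f=\lambda_p$, and $\Ker(\dd E)$ has an $A_p$-orthogonal complement on which
\[\langle A_pv,v\rangle=\dd^2f(\dd E\,v,\dd E\,v).\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:lagrange}, the map $(v,\mu)\mapsto\dd E\,v$ is bijective on the solutions of \eqref{eq:jacobi}. So $\dd E$ is onto. If $v\in\Ker(\dd E)$ is $A_p$-orthogonal to $\Ker(\dd E)$, it satisfies \eqref{eq:jacobi} for some $\mu$, and hence $v=0$. The equality $\dd f=\lambda_p$ is \eqref{eq:gauss}. Finally, let $v$ be the derivative of $q\mapsto u_{p(q)}$ in a direction $w$. Then $\dd E\,v=w$ and $A_pv=\dd E^*\big(\dd^2f(w,\cdot)\big)$. These vectors $v$ form the required complement.
\end{proof}

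Thus, for a regular covector, $\Omega_{\exp(p)}$ is a manifold near $u_p$, and $u_p$ is a nondegenerate critical point of the action with Morse index $\ind(p)$. Distinct regular covectors give distinct geodesics on $[0,1]$. Indeed, $u_p$ is the control of least norm of the geodesic, and it determines $\lambda_p$ because $\dd E$ is onto.

\begin{prop}\label{prop:dense}
The regular covectors form an open and dense subset of $T_xM^*$.
\end{prop}
\begin{proof}
Otherwise $\exp$ has constant rank $d<n$ on some non empty open set $O$. After shrinking $O$, we may assume that $\exp$ is a submersion with connected fibers from $O$ onto a $d$-dimensional submanifold $S\subset M$. By \eqref{eq:gauss}, $H$ is constant on the fibers. So $H=f\circ\exp$ for a smooth function $f$ on $S$, and the restriction of $\lambda_p$ to $TS$ is $\dd f$.

Fix $q\in S$. The map $p\mapsto\lambda_p$ is an embedding, being a restriction of the Hamiltonian flow. It sends the fiber of $O$ over $q$, which has dimension $n-d$, into the affine space
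\[\big\{\lambda\in T_qM^*:\lambda\vert_{T_qS}=\dd f(q)\big\},\]
which has the same dimension. The image is therefore open in this affine space. On the image we have $H(\lambda_p)=H(p)=f(q)$. Since $H$ is a quadratic form on $T_qM^*$, it must vanish on the direction of the affine space, that is, on the annihilator of $T_qS$. This means that $\D_q\subset T_qS$.

Hence the fields $X_i$ are tangent to $S$, and so are all their brackets. This contradicts the bracket generating condition.
\end{proof}

\subsection{Penalized action functionals}\label{sub:penal}
Fix $y\in M$ and a coordinate ball $B=\{q:|q|<r\}$, with origin at $y$ and with closure contained in the chart. The function
\[\rho(q)=\frac{|q|^2}{r^2-|q|^2}=\sum_{l\ge1}\Big(\frac{|q|}r\Big)^{2l}\]
is proper on $B$, and its Hessian is at least $2r^{-2}$ times the identity. For $K>0$ and $a\in{\R^n}^*$ we define, on the open set $E^{-1}(B)\subset\Hi$,
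\begin{equation}\label{eq:penal}
F_{K,a}=J+\varphi\circ E,\qquad\text{where }\varphi(q)=K\rho(q)-a(q).
\end{equation}
Observe that $F_{K,a}=J$ on $\Omega_y$, and that $F_{K,a}\ge J-r|a|$ everywhere.

\begin{lem}\label{lem:PS}
The sets $\{F_{K,a}\le c\}$ are closed in $\Hi$. If $K_\nu\to K>0$, if $F_{K_\nu,a}(u_\nu)$ is bounded and if $\nabla F_{K_\nu,a}(u_\nu)\to0$, then a subsequence of $u_\nu$ converges in $E^{-1}(B)$.
\end{lem}
\begin{proof}
A bound on the functional bounds $\|u\|$ and confines $E(u)$ to a compact subset of $B$. This gives the first assertion, and it allows us to assume that $u_\nu$ converges weakly to a point of $E^{-1}(B)$. The gradient of \eqref{eq:penal} is $u+\dd E(u)^*\dd\varphi$. Its second term converges strongly along the sequence, by Lemma~\ref{lem:weak}. Hence so does $u_\nu$.
\end{proof}

By Lemma~\ref{lem:lagrange}, the critical points of $F_{K,a}$ correspond bijectively, through $p\mapsto u_p$, to the solutions of $\Psi(p)=a$, where
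\[\Psi:\exp^{-1}(B)\longrightarrow{\R^n}^*,\qquad\Psi(p)=\lambda_p+K\,\dd\rho\big(\exp(p)\big).\]
The Hessian of $F_{K,a}$ at $u_p$ is the quadratic form
\begin{equation}\label{eq:hessian}
Q_p(v)=\langle A_pv,v\rangle+K\,\dd^2\rho(\dd E\,v,\dd E\,v).
\end{equation}
If $p$ lies on a sheet with action function $f$, then $\exp(p)$ is a critical point of $f+\varphi$, and Lemma~\ref{lem:sheet} gives
\begin{equation}\label{eq:index}
\ind(Q_p)=\ind(p)+\ind\big(\dd^2(f+\varphi)\big).
\end{equation}

\begin{prop}\label{prop:generic}
Fix $K>0$. For almost every $a$, all critical points of $F_{K,a}$ are nondegenerate. For a residual set of $a$, they are nondegenerate and correspond to regular covectors.
\end{prop}
\begin{proof}
A vector $v$ lies in the kernel of $Q_p$ exactly when it satisfies \eqref{eq:jacobi} with $\mu=-K\,\dd^2\rho(\dd E\,v,\cdot)$. By Lemma~\ref{lem:lagrange}, this identifies the kernel of $Q_p$ with that of $\dd\Psi(p)$. So all critical points are nondegenerate if and only if $a$ is a regular value of $\Psi$. The critical values of $\Psi$ form a $\sigma$-compact set of measure zero, by Sard's theorem, and hence a meager set.

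Let $Z$ be the set of non regular covectors, which is closed and nowhere dense by Proposition~\ref{prop:dense}. The part of $Z$ where $\dd\Psi$ is invertible is a countable union of compact nowhere dense sets, near each of which $\Psi$ is a diffeomorphism. Its image under $\Psi$ is therefore meager. It suffices to take $a$ outside the two meager sets.
\end{proof}

Suppose that $F=F_{K,a}$ has only nondegenerate critical points. By Lemma~\ref{lem:PS} it is bounded below, has complete sublevels and satisfies the Palais--Smale condition, so the Morse theory of \cite{Palais} applies. There are finitely many critical points below each level. Each set $\{F<c\}$, with $c\le\infty$, has the homotopy type of a CW complex with one $k$-cell for each critical point of index $k$ that it contains. In particular, the minimax value of $F$ on a non zero class of $H_k\big(E^{-1}(B)\big)$ is attained at a critical point of index $k$.

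\begin{cor}\label{cor:finite}
For every $y\in M$ and every $c<\infty$, the sum $\sum_k\beta_k(y,c)$ is finite.
\end{cor}
\begin{proof}
Take $B$ as in Lemma~\ref{lem:retract} and $F$ as above. The inclusion $\Omega_y^c\subset E^{-1}(B)$ factors through $\{F<c\}$, which has the homotopy type of a finite complex.
\end{proof}

\section{Morse Theory for Normal Geodesics}\label{sec:main}

For $y\in M$ and an open interval $I\subset\R$, let $N_j(y,I)\in\mathbb N\cup\{\infty\}$ be the number of regular covectors $p$ such that
\[\exp(p)=y,\qquad\ind(p)=j,\qquad H(p)\in I.\]
We write $N_j(y,c)$ when $I=\left]-\infty,c\right[$, and $N_j(y)$ when $I=\R$. If $y$ is a regular value of $\exp$, these numbers count all the normal geodesics from $x$ to $y$, parameterized on $[0,1]$. Such a point $y$ need not be a regular value of $E$.

We can now state our main result. It is proved in Subsection~\ref{sub:proof}.

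\begin{teo}\label{thm:main}
Let $(M,\D,g)$ be a complete sub-Riemannian manifold of dimension $n$ and let $x\in M$. There is a residual set $\mathcal R\subset M$ of regular values of $\exp$ such that the following holds for every $y\in\mathcal R$, every $k\ge0$ and every field of coefficients.
\begin{enumerate}
\item\label{itm:minimax} For every non zero $\alpha\in H_k(\Omega_y)$ and every $\eps>0$ there is a normal geodesic from $x$ to $y$ whose index lies in $[k-n,k]$ and whose action differs from $c(\alpha)$ by less than $\eps$.
\item\label{itm:weak} Let $c\in\left]0,\infty\right]$. If $N_j(y,c)$ is finite for $k-n\le j<k$, then $N_k(y,c)\ge\beta_k(y,c)$. In all cases, therefore,
\[\sum_{j=k-n}^kN_j(y,c)\ge\beta_k(y,c).\]
\item\label{itm:strong} If $N_j(y)$ is finite for all $j\le k$, then $\Omega M$ is homotopy equivalent to a CW complex with exactly $N_j(y)$ cells in each dimension $j\le k$. In particular,
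\[\sum_{j=0}^k(-1)^{k-j}N_j(y)\ge\sum_{j=0}^k(-1)^{k-j}b_j.\]
\end{enumerate}
\end{teo}

\begin{cor}\label{cor:serre}
If $M$ is not contractible, every $y\in\mathcal R$ is joined to $x$ by infinitely many normal geodesics, and their lengths are unbounded.
\end{cor}
\begin{proof}
The homology of $\Omega M$ is infinite dimensional over a suitable field. If $\pi_1(M)$ is infinite, this is true in degree zero. If $\pi_1(M)$ is finite, the universal cover of $M$ is not contractible, and the claim is a theorem of Serre \cite{Serre}. By Corollary~\ref{cor:finite}, the minimax values $c(\alpha)$ are then unbounded. Now apply item~\eqref{itm:minimax}.
\end{proof}

Since regular covectors lie on sheets, it follows that, for each $l$, an open and dense set of points is joined to $x$ by at least $l$ normal geodesics.

\begin{cor}\label{cor:gromov}
Let $M$ be closed and simply connected. There is a constant $C$ such that, for all $y\in\mathcal R$ and all $L>0$, the number of normal geodesics from $x$ to $y$ of length less than $L$ is at least
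\[\sum_{k+1<L/C}b_k.\]
In particular, this number grows at least exponentially in $L$ if $M$ is rationally hyperbolic.
\end{cor}
\begin{proof}
If the number is finite, item~\eqref{itm:weak} bounds it below by $\sum_k\beta_k(y,L^2/2)$. So it suffices to represent each class of $H_k(\Omega_y)$ by controls of norm at most $C(k+1)$.

Extend $g$ to a Riemannian metric. By Gromov's theorem (see \cite{Gromov} and \cite[Chapter~5]{Paternain}), each $k$-dimensional homology class of the space of paths from $x$ to $y$ is represented by broken geodesics $\gamma$ of length at most $C_0(k+1)$, with $C_0$ independent of $k$ and $y$. We parameterize them with constant speed.

Apply Lemma~\ref{lem:section} to the compact set $M$, with $\eps$ less than half the injectivity radius. Choose $\delta<\eps$ such that $\sigma$ is defined, with $\|\sigma\|\le C_1$, on all pairs at Riemannian distance at most $\delta$. Let $l=\lceil C_0(k+1)/\delta\rceil$, and replace $\gamma$ by the concatenation of the controls
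\[\sigma\big(\gamma(\tfrac{i-1}l),\gamma(\tfrac il)\big),\qquad i=1,\ldots,l.\]
This control depends continuously on $\gamma$ and has norm at most $C_1l$. Its trajectory stays within $2\eps$ of $\gamma$, so the new cycle represents the same class.
\end{proof}

\begin{example}
Let $\Delta$ be the distribution on $\R^4$ constructed in \cite{LRT}, whose endpoint map at the origin has no regular values. Take $M=\R^4\times S^2$, $\D=\Delta\oplus TS^2$ and $x\in\{0\}\times S^2$. Then {\em every\/} space $\Omega_y$ contains singular curves. Nevertheless, for any complete metric on $\D$, a generic $y$ is joined to $x$ by infinitely many nondegenerate normal geodesics.
\end{example}

\begin{example}
Consider the constrained Lagrangian $\frac12g(v,v)-V$, with $V$ smooth and bounded above. Its vakonomic motions are the solutions of the Hamiltonian $H+V$ (see \cite{PT}). For $e>\sup V$, the level $\{H+V=e\}$ is also a level of the Hamiltonian of the complete metric $(e-V)g$. Thus, if $M$ is not contractible, a generic configuration is reached from $x$ by infinitely many vakonomic motions of energy $e$.
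\end{example}

\begin{rem}
We point out what is not proved. We do not claim that $\mathcal R$ has full measure. Nor do we know whether $N_k(y)\ge b_k$ remains true when infinitely many geodesics have a smaller index. Outside $\mathcal R$, a minimax value need not be the action of any normal geodesic, even for $k=0$ (see \cite{Mo}). Sharper statements hold in the absence of Goh curves; see Theorem~\ref{thm:allpairs}.
\end{rem}

\subsection{Counting critical points on the sheets}\label{sub:count}
We first prove the Morse inequalities at points where the relevant numbers of geodesics are locally constant.

\begin{prop}\label{prop:count}
Let $y\in M$ and $k\ge0$.
\begin{enumerate}
\item[(a)] If the functions $N_j(\cdot,c)$, for $k-n\le j\le k$, are finite and constant near $y$, then $N_k(y,c)\ge\beta_k(y,c)$.
\item[(b)] If the functions $N_j(\cdot)$, for $j\le k$, are finite and constant near $y$, then $\Omega M$ is homotopy equivalent to a CW complex with exactly $N_j(y)$ cells in each dimension $j\le k$.
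\end{enumerate}
\end{prop}
\begin{proof}
(a) Choose a ball $B$ as in Lemma~\ref{lem:retract} on which the given functions are constant. We take it so small that the sheets through the finitely many covectors counted at $y$ are defined near $\overline B$, are pairwise disjoint, and have action less than $c$. Let $f_1,\ldots,f_l$ be their action functions. Since the counts are constant, {\em every\/} regular covector over $B$ with index in $[k-n,k]$ and action less than $c$ lies on one of these sheets.

Choose $K$ so large that each $f_i+K\rho$ has positive definite Hessian on $B$. Fix $c'<c$. Take $a$ in the residual set of Proposition~\ref{prop:generic}, with $c'+r|a|<c$, and put $F=F_{K,a}$. We have
\[\Omega_y^{c'}\subset\{F<c'\}\subset E^{-1}(B),\]
and the last space is homotopy equivalent to $\Omega_y$. Hence $\dim H_k(\{F<c'\})\ge\beta_k(y,c')$, and $F$ has at least $\beta_k(y,c')$ critical points of index $k$ below the level $c'$.

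Let $u_p$ be one of them. Then $p$ is regular and $H(p)<c$, and \eqref{eq:index} shows that $k-n\le\ind(p)\le k$. So $p$ lies on the $i$-th sheet for some $i$, and $\exp(p)$ is a critical point of $f_i+\varphi$. This function has positive definite Hessian. It therefore has at most one critical point, and $\ind(p)=k$ by \eqref{eq:index}. We conclude that $N_k(y,c)\ge\beta_k(y,c')$, and we let $c'$ tend to $c$.

(b) Make the same choices with $c=\infty$, using all the sheets of index at most $k$. By \eqref{eq:index}, every critical point of $F$ of index at most $k$ lies on one of them. Each function $f_i+\varphi$ is proper, bounded below and strictly convex, so each sheet carries exactly one critical point of $F$. Its index is that of the sheet. Thus $F$ has exactly $N_j(y)$ critical points of index $j$ for every $j\le k$. The conclusion follows because $E^{-1}(B)$ is homotopy equivalent to $\Omega M$.
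\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}
The argument needs one further fact, on the approximation of minimax values, which we defer to Lemma~\ref{lem:postponed}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every regular covector lies on a sheet. Hence the sets
\[U_{j,I,l}=\big\{y\in M:N_j(y,I)\ge l\big\}\]
are open, and their boundaries are closed and nowhere dense. The critical values of $\exp$ form a $\sigma$-compact null set, which is meager. Let $\mathcal R$ be the set of regular values of $\exp$ that lie on the boundary of no $U_{j,I,l}$, where $j$ and $l$ are integers and $I$ has rational or infinite endpoints. Then $\mathcal R$ is residual.

For $y\in\mathcal R$ and such an interval $I$, the function $N_j(\cdot,I)$ is constant near $y$ whenever it is finite at $y$. Indeed, if $N_j(y,I)=l$, then $y$ belongs to $U_{j,I,l}$ and does not belong to the closure of $U_{j,I,l+1}$.

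To prove \eqref{itm:minimax}, let $I$ be an interval with rational endpoints and length less than $\eps$ that contains $c(\alpha)$. If $N_j(y,I)=0$ for all $j\in[k-n,k]$, the same is true at all points near $y$. This contradicts Lemma~\ref{lem:postponed}.

To prove \eqref{itm:weak}, we may assume that $N_k(y,c)$ is finite as well. For each rational $c'<c$, the functions $N_j(\cdot,c')$ with $k-n\le j\le k$ are then finite and constant near $y$. Proposition~\ref{prop:count}(a) gives
\[N_k(y,c)\ge N_k(y,c')\ge\beta_k(y,c'),\]
and we let $c'$ tend to $c$. Item \eqref{itm:strong} follows in the same way from Proposition~\ref{prop:count}(b).
\end{proof}

It remains to prove the approximation lemma. Notice that it holds at every point of $M$.

\begin{lem}\label{lem:postponed}
Let $y\in M$ and let $\alpha\in H_k(\Omega_y)$ be non zero. There is a sequence of regular covectors $p_\nu$ such that
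\[\exp(p_\nu)\to y,\qquad H(p_\nu)\to c(\alpha),\qquad k-n\le\ind(p_\nu)\le k.\]
\end{lem}
\begin{proof}
Fix $0<\eps<\frac12$ and an arbitrarily small ball $B$ as in Lemma~\ref{lem:retract}. By Proposition~\ref{prop:generic} and Fubini's theorem, there is $a$ with $r|a|\le\eps$ such that $F_K=F_{K,a}$ has only nondegenerate critical points for almost every $K\in[1,2]$. We call these values of $K$ {\em good}. Let $\kappa(K)$ be the minimax value of $F_K$ on the image of $\alpha$ in $H_k\big(E^{-1}(B)\big)$.

The function $\kappa$ is non decreasing, because $\rho\ge0$. Since $F_K=J$ on $\Omega_y$, we have $\kappa(K)\le c(\alpha)$. Since $J\le F_K+\eps$, the estimate \eqref{eq:retract} gives
\[c(\alpha)\le(1+2\eps)\big(\kappa(K)+\eps\big)+\eps.\]
With $\delta=\eps\big(2c(\alpha)+3\big)$ we thus have
\begin{equation}\label{eq:pinch}
c(\alpha)-\delta\le\kappa(K)\le c(\alpha),\qquad1\le K\le2.
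\end{equation}
Consequently $\int_1^2\kappa'\le\delta$. So there is a good $K\in\left]1,2\right[$ at which $\kappa$ is differentiable and $\kappa'(K)\le2\delta$.

Take good values $K_l\to K$, with $K_l\ne K$, and critical points $u_l$ of $F_{K_l}$ of index $k$ with $F_{K_l}(u_l)=\kappa(K_l)$. By Lemma~\ref{lem:PS} we may assume that $u_l$ converges to a critical point $u$ of $F_K$, with $F_K(u)=\kappa(K)$. This point is nondegenerate, and hence has index $k$. By the Implicit Function Theorem, the critical points of $F_s$ near $u$ form a smooth curve $u(s)$ for $s$ near $K$, and $u_l=u(K_l)$ for large $l$. Therefore
\[\kappa'(K)=\frac{\dd}{\dd s}\Big\vert_{s=K}F_s\big(u(s)\big)=\rho\big(E(u)\big).\]
It follows that $0\le K\rho\big(E(u)\big)\le4\delta$. Together with \eqref{eq:pinch}, this yields
\[\big|J(u)-c(\alpha)\big|\le5\delta+\eps.\]

Write $u=u_p$, with $\Psi(p)=a$. The covector $p$ need not be regular, but by Proposition~\ref{prop:dense} there are regular covectors $p'$ arbitrarily close to it. For these, $\exp(p')\in B$ and $H(p')$ is close to $J(u)$. The form $Q_{p'}$ defined by \eqref{eq:hessian} is close in norm to $Q_p$, so it has index $k$. On $\Ker\big(\dd E(u_{p'})\big)$, which has codimension $n$, it coincides with $\langle A_{p'}v,v\rangle$. Hence $k-n\le\ind(p')\le k$. Letting $\eps$ and the radius of $B$ tend to zero, we obtain the required sequence.
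\end{proof}

\section{Prescribed Endpoints and Closed Geodesics}\label{sec:goh}

The covectors of Lemma~\ref{lem:postponed} may escape to infinity. In this section we use the bound on their indices to determine when this can happen.

\begin{defin}
A {\em Goh curve\/} is a trajectory of a bounded control along which some non zero covector, transported by the flow of the control, annihilates $\D+[\D,\D]$ at all times.
\end{defin}

There are no Goh curves, not even constant ones, if $\D$ has {\em step two}, that is, if $\D+[\D,\D]=TM$. A generic distribution of rank at least three has no non constant Goh curves \cite{CJT}. The next lemma adapts to geodesics of bounded index a well-known argument for minimizers (see \cite{AS} and \cite[Chapter~12]{ABB}).

\begin{lem}\label{lem:compact}
Let $\Gamma_\nu:[0,1]\to TM^*$ be solutions of the Hamilton equations with bounded action and with index at most $k$. Suppose that the initial and final points of their projections converge to $x$ and $y$, and that no Goh curve joins $x$ to $y$. Then $\Gamma_\nu$ has a convergent subsequence.
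\end{lem}
\begin{proof}
Let $u_\nu$ be the controls and let $\lambda_\nu=\Gamma_\nu(1)$, read in a chart around $y$. It suffices to show that $\lambda_\nu$ is bounded. If it is not, we may assume that $|\lambda_\nu|\to\infty$ and that $\lambda_\nu/|\lambda_\nu|\to\mu\ne0$. The controls are uniformly bounded, so we may also assume that they converge weakly to a bounded control $u\in\Omega_y$.

Divide the equation $u_\nu=\dd E^*\lambda_\nu$ by $|\lambda_\nu|$. Lemma~\ref{lem:weak} gives $\mu\circ\dd E(u)=0$, so the covector $\eta(t)$ transported from $\mu$ annihilates $\D$. The corresponding operators $A_\nu$ have index at most $k+n$ on $\Hi$, and $A_\nu/|\lambda_\nu|$ converges in norm to the form $-\mu\circ\dd^2E(u)$. This form therefore has index at most $k+n$.

Suppose that $\omega=\eta(\tau)\big([X_i,X_j]\big)\ne0$ for some $\tau\in\left]0,1\right[$ and some $i,j$. Let $w\in\Hi$ have mean zero, with all components zero except $w_i$ and $w_j$. Put $v(t)=s^{-1/2}w\big((t-\tau)/s\big)$ on $[\tau,\tau+s]$, and $v=0$ elsewhere. For $h=\mu$, the quadratic term of \eqref{eq:expansion} is
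\[s\,\Big(\omega\iint_{t'<t}w_i(t')\,w_j(t)\,\dd t'\,\dd t+o(1)\,\|w\|^2\Big)\qquad\text{as }s\to0.\]
The double integral is positive definite on the span of the pairs $(\cos2\pi lt,\sin2\pi lt)$, $l\ge1$, and negative definite on the span of the pairs $(\cos2\pi lt,-\sin2\pi lt)$. So $-\mu\circ\dd^2E(u)$ has infinite index, which is impossible. Hence $\eta$ annihilates $[\D,\D]$ too, and $u$ defines a Goh curve from $x$ to $y$, contrary to the hypothesis.
\end{proof}

\begin{teo}\label{thm:allpairs}
Let $(M,\D,g)$ be complete, and suppose that no Goh curve joins $x$ to $y$.
\begin{enumerate}
\item Every minimax value $c(\alpha)$ is the action of a normal geodesic from $x$ to $y$. If $M$ is not contractible, there are infinitely many such geodesics, of unbounded length.
\item If $y$ is a regular value of $\exp$, then $\beta_k(y,c)\le N_k(y,c)<\infty$ for all $k$ and all $c<\infty$.
\end{enumerate}
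In particular, if $\D$ has step two, the first statement holds for every $y$ and the second for almost every $y$.
\end{teo}
\begin{proof}
The first statement follows from Lemmas~\ref{lem:postponed} and~\ref{lem:compact}, together with the unboundedness of the minimax values shown in the proof of Corollary~\ref{cor:serre}.

For the second, consider the covectors over $y$ with index at most $k$ and action at most $c$. They are regular, hence isolated, and they form a compact set by Lemma~\ref{lem:compact}. So they are finite in number. Let $c'<c$ be different from their actions, and let $j\le k$. By Lemma~\ref{lem:compact} again, any sequence of covectors counted by $N_j(y_\nu,c')$, with $y_\nu\to y$, accumulates at a covector counted by $N_j(y,c')$. Its terms close to this covector lie on the sheet through it. Thus $N_j(\cdot,c')$ is constant near $y$. Apply Proposition~\ref{prop:count}(a) and let $c'$ tend to $c$.
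\end{proof}

We conclude by penalizing the condition that a curve be closed.

\begin{teo}\label{thm:closed}
On every closed sub-Riemannian manifold of step two, the Hamiltonian $H$ has a periodic solution with $H>0$. In other words, there is a non constant closed normal geodesic.
\end{teo}
\begin{proof}
Let $\delta$ be the distance of a Riemannian metric extending $g$, and let $r$ be smaller than its injectivity radius. Put $\rho=\delta^2/(r^2-\delta^2)$, and consider the functionals
\[F_K(q,u)=J(u)+K\rho\big(q,E_q(u)\big)\]
on the open set $\mathcal U=\big\{(q,u)\in M\times\Hi:\delta\big(q,E_q(u)\big)<r\big\}$. As in Lemma~\ref{lem:PS}, they have complete sublevels and satisfy the Palais--Smale condition. Their Hessians are compact perturbations of the identity.

Let $\Lambda M$ be the free loop space. For some $k$, the group $H_k(\Lambda M;\mathbb Z)$ contains a class that does not come from the constant loops. If $\pi_1(M)\ne1$ we may take $k=0$. Otherwise we take the least $k$ with $\pi_{k+1}(M)\ne0$, and use the Hurewicz theorem and the fact that $M$ is a retract of $\Lambda M$. Using Lemma~\ref{lem:section} as in the proof of Corollary~\ref{cor:gromov}, we represent this class by a cycle $Z\subset\mathcal U$ of closed horizontal curves. Let $\kappa(K)$ be the minimax value of $F_K$ on $[Z]\in H_k(\mathcal U;\mathbb Z)$.

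Clearly $\kappa(K)\le\max_ZJ$. For small $\eps>0$, the set $M\times\{J<\eps\}$ is contained in $\mathcal U$, contains $\{F_K<\eps\}$, and deforms onto $M\times\{0\}$. Closing each curve by a short Riemannian geodesic maps $\mathcal U$ to $\Lambda M$, so $[Z]$ does not come from this set. Hence $\kappa(K)\ge\eps$ for all $K$.

For a functional with the properties listed above, the minimax level of a non zero $k$-dimensional homology class contains a critical point of Morse index at most $k$ (see \cite{Viterbo} and \cite[Chapter~10]{Gh}). Let $(q_K,u_K)$ be such a point. By Lemma~\ref{lem:lagrange}, stationarity in $u$ says that $u_K$ is the control of a solution $\Gamma_K$ of the Hamilton equations with $\Gamma_K(1)=-K\,\partial_2\rho$. Stationarity in $q$ says that $\Gamma_K(0)=K\,\partial_1\rho$. Restricting the Hessian to the variations that fix both endpoints, we see that $\Gamma_K$ has index at most $k$.

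Since $K\rho$ is bounded, the distance $\delta_K$ between the two endpoints tends to zero. By Lemma~\ref{lem:compact}, the solutions $\Gamma_K$ converge to a solution $\Gamma$ along some sequence $K\to\infty$. The two boundary conditions show that $\Gamma_K(1)$ is the parallel transport of $\Gamma_K(0)$ along the short geodesic between the endpoints, and that $|\Gamma_K(0)|\ge2K\delta_K/r^2$. The first fact gives $\Gamma(1)=\Gamma(0)$. The second shows that $K\delta_K$ is bounded, so that $K\rho\to0$. Therefore $H(\Gamma)=\lim\kappa(K)\ge\eps$.
\end{proof}

\end{document}
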